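\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\softo}{\widetilde{\mathcal{O}}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\title{\bf All-Pairs $k$-Reachability in $\bigo(n^{\omega})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-reachability problem asks whether a directed graph contains $k$ edge-disjoint (or vertex-disjoint) paths from one given vertex to another. For every fixed $k$, we give a deterministic algorithm that solves this problem for all pairs of vertices in $\bigo(n^\omega)$ time. Here $n$ is the number of vertices and $\omega>2$ is any exponent at which integer matrices can be multiplied. The algorithm reports a minimum cut for every pair that has fewer than $k$ disjoint paths. Its running time matches that of transitive closure.

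Previously, deterministic bounds within a polylogarithmic factor of $n^\omega$ were known only for $k\le2$ and for acyclic graphs. The known algorithms for the remaining cases are randomized and report no cuts. We also give a deterministic $\bigo(mn^{1+\delta})$ bound for graphs with $m$ edges, for any $\delta>0$, and a randomized algorithm that reports the cuts in $k^{\bigo(1)}\softo(n^\omega)$ time for arbitrary $k$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph (digraph) with $n$ vertices and $m\ge n$ edges, and let $\lambda(s,t)$ be the maximum number of edge-disjoint paths from $s$ to $t$. By Menger's theorem, $\lambda(s,t)$ is also the size of a minimum $(s,t)$-cut. In the \emph{all-pairs $(k+1)$-reachability problem} we must decide, for all $s\ne t$, whether $\lambda(s,t)>k$. When the answer is negative we also want a \emph{witness}, namely a minimum cut. From here on, $k$ always denotes the largest cut size of interest.

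The case $k=0$ is transitive closure, which takes $\bigo(n^\omega)$ time~\cite{FM}. Georgiadis, Graf, Italiano, Parotsidis and Uzna\'nski~\cite{GGIPU} solved the case $k=1$, deterministically and with witnesses, in $\bigo(n^\omega\log n)$ time. They asked whether $\softo(n^\omega)$ time is possible for larger $k$.

\paragraph{Our Results.}
We extend their theorem to every fixed $k$ and remove the logarithmic factor.

\begin{theorem}\label{thm:main}
For every fixed $k$, there is a deterministic algorithm that finds, in any digraph, all pairs $(s,t)$ with $\lambda(s,t)\le k$ and a minimum cut for each of them, in $\bigo(n^\omega)$ time. Without fast matrix multiplication, the same can be done in $\bigo(mn^{1+\delta})$ time for any fixed $\delta>0$.
\end{theorem}

The theorem carries over to vertex-disjoint paths, and it yields all dominator trees of a digraph in $\bigo(n^\omega)$ time. Its hidden constant grows very quickly with $k$. If randomization is allowed, a separate and simpler argument gives a polynomial dependence.

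\begin{theorem}\label{thm:rand}
For arbitrary $k$, the output of Theorem~\ref{thm:main} can be computed, with high probability, in $k^{\bigo(1)}\softo(n^\omega)$ time.
\end{theorem}

\paragraph{Related Work.}
Cheung, Lau and Leung~\cite{CLL} compute all values $\lambda(s,t)$ in randomized $\softo(m^\omega)$ time. Akmal and Jin~\cite{AJ} adapted this approach to bounded connectivity (see also~\cite{Akmal}), after Abboud et al.~\cite{AGI} had done so for vertex connectivity. Abboud et al.\ also gave deterministic algorithms with witnesses for directed acyclic graphs (DAGs). For fixed $k$, the closest results compare as follows.

\begin{center}
\begin{tabular}{lllll}
\hline
Reference & Input & Time & Deterministic & Cuts\\\hline
\cite{GGIPU} & digraphs, $k=1$ & $\bigo(n^\omega\log n)$ & yes & yes\\
\cite{AGI} & DAGs & $n^\omega(\log n)^{4^{k+o(k)}}$ or $\bigo(mn)$ & yes & yes\\
\cite{AJ} & digraphs & $\softo(n^\omega)$ & no & no\\
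Theorem~\ref{thm:main} & digraphs & $\bigo(n^\omega)$ or $\bigo(mn^{1+\delta})$ & yes & yes\\\hline
\end{tabular}
\end{center}

For growing $k$, the $\softo((kn)^\omega)$ bound of~\cite{AJ} remains better than Theorem~\ref{thm:rand} if only the values are needed.

We decompose the graph by a variant of the hierarchy of unbreakable terminal sets of Hoppenworth, Saranurak and Wang~\cite{HSW}, which builds on~\cite{LPS}, and we use their terminal exchange argument. Lee and Fan~\cite{LF} construct such a hierarchy for $k=2$ in randomized $\softo(n^{(3+\omega)/2})$ time. This is too slow for us, so we give a deterministic $\softo(n^2)$ construction for every fixed $k$. Related hierarchies are used in~\cite{HJS} to reduce approximate flow problems to DAGs.

\paragraph{Our Techniques.}
As in~\cite{AGI}, we compute for each pair all the small cuts that are closest to the source. There are few of them, by Marx's theory of important cuts~\cite{Marx}. We encode families of cuts by nonnegative polynomials, so that combining families amounts to adding coefficients. This replaces the superimposed codes of~\cite{GGIPU,AGI}, whose length grows with $n$.

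To break the cycles of a strongly connected component, we turn its terminals into additional sources. This is harmless for a cut with few terminals on its sink side. Any other small cut has almost all terminals on its sink side, and we can then guess the edges of the cut that separate them. At most $k$ edges are guessed along any branch of the recursion, which keeps the number of subproblems small.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects facts about cuts. Section~\ref{sec:dag} gives the tools for the acyclic parts of a graph, Section~\ref{sec:scc} decomposes strongly connected graphs, and Section~\ref{sec:general} combines the two to prove Theorem~\ref{thm:main}. Sections~\ref{sec:lower}--\ref{sec:app} contain the lower bound, the extensions (including Theorem~\ref{thm:rand}) and an application.

\section{Preliminaries}\label{sec:prelim}

The input graph is simple, but auxiliary graphs may have parallel edges. We write SCC for strongly connected component, and $\delta^-(X)$ and $\delta^+(X)$ for the sets of edges that enter and leave a vertex set $X$.

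We use a RAM with $\Theta(\log n)$-bit words. Throughout, $\omega>2$ is a constant such that $N\times N$ matrices of word-size integers can be multiplied in $\bigo(N^\omega)$ time. Any constant above the matrix multiplication exponent qualifies. Except in Theorem~\ref{thm:rand} and its proof, $k\ge1$ is fixed and hidden constants may depend on it. The notation $\softo$ hides powers of $\log n$. We set
\[
\kappa=k(k+1),\qquad q=k2^{k+3}.
\]

\paragraph{Important cuts.}
Let $W$ and $Y$ be vertex sets of a digraph $\Gamma$. An edge set $M$ is a \emph{$(W,Y)$-cut} if $\Gamma\setminus M$ has no path from $W$ to $Y$. Let $B_M$ be the set of vertices that reach $Y$ in $\Gamma\setminus M$. An inclusion-minimal cut $M$ is \emph{important} if no cut $N$ has $|N|\le|M|$ and $B_N\supsetneq B_M$.

\begin{property}[\cite{Marx}, {\cite[Chapter 8]{Cygan}}]\label{prop:imp}
There are at most $4^k$ important $(W,Y)$-cuts of size at most $k$. For fixed $k$ they can be listed in linear time.
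\end{property}

\paragraph{Closest sets.}
An edge set $N$ \emph{covers} $M$ with respect to $W$ if the tail of every edge of $M\setminus N$ is unreachable from $W$ in $\Gamma\setminus N$. Equivalently, every walk from $W$ whose last edge is in $M$ meets $N$. It suffices to check walks with no earlier edge in $M$. Covering is transitive.

The set $M$ is \emph{closest to $W$} if no $N\ne M$ with $|N|\le|M|$ covers it. This notion is \emph{local}: it depends only on the part of $\Gamma$ from which $M$ can be reached.

\begin{lemma}\label{lem:closest}
\begin{enumerate}
\item[(a)] Every edge set $M$ is covered by a closest set of size at most $|M|$.
\item[(b)] If $M$ is closest to $W$, then every subset of $M$ is closest to every superset of $W$.
\item[(c)] A closest minimal $(W,Y)$-cut is important.
\item[(d)] Let $M$ be a closest minimal $(W,Y)$-cut with $|M|\le k$. There is $W_0\subseteq W$ with $|W_0|\le\kappa$ such that $M$ is a closest minimal $(W',Y)$-cut whenever $W_0\subseteq W'\subseteq W$.
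\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $S_N$ be the set of vertices reachable from $W$ in $\Gamma\setminus N$. Choose $N$ covering $M$ with $|N|$ minimum and, subject to that, with $S_N$ minimal. All tails of $N$ lie in $S_N$, since otherwise an edge could be dropped. If $N'$ covers $N$ and $|N'|\le|N|$, then $N'$ covers $M$ and $S_{N'}\subseteq S_N$. So $S_{N'}=S_N$, which forces $N\subseteq N'$ and hence $N'=N$.

(b) If $N$ covers $M'\subseteq M$ and $|N|\le|M'|$, then $N\cup(M\setminus M')$ covers $M$ and so equals $M$. Hence $N=M'$. Enlarging $W$ only makes covering harder.

(c) Suppose that $N$ is a cut with $|N|\le|M|$ and $B_N\supsetneq B_M$. The heads of $M$ lie in $B_M$. So the tails of $M\setminus N$ lie in $B_N$, and they are unreachable from $W$ in $\Gamma\setminus N$. Thus $N\neq M$ covers $M$, a contradiction.

(d) Redirect all edges of $M$ to a new sink $z$. The sets covering $M$ are exactly the $(W,z)$-cuts of the new graph. Fix $e\in M$ and replace it by $k+1$ parallel copies. Since $M$ is closest, there is now no cut of size at most $|M|$, so there are $|M|+1$ edge-disjoint paths from $W$ to $z$. Let $W_0$ consist of their first vertices, over all $e\in M$. With respect to any $W'\supseteq W_0$, a set of at most $|M|$ edges that covers $M$ must contain every $e\in M$. So $M$ is closest to $W'$. In particular, $W'$ reaches the tail of each $e\in M$ while avoiding $M\setminus\{e\}$. The head of $e$ is in $B_M$, so $M$ is a minimal $(W',Y)$-cut.
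\end{proof}

\section{Propagating cuts along acyclic parts}\label{sec:dag}

In this section we show how to obtain the cuts of a vertex from those of its predecessors. Let $\Gamma$ be a digraph of size polynomial in $n$, with an \emph{edge budget} $j\le k$ and a set $W$ of \emph{sources} that have no incoming edges. The sources are partitioned into $\bigo(\log n)$ \emph{groups}. Let $Q$ be $q$ times the number of groups.

\subsection{Lists of blocking sets}

An \emph{item} is an edge or a source. We write a set of items as $X=M\cup A$, where $M$ holds the edges and $A$ the sources. We say that $X$ \emph{blocks} a vertex set $Y$ if $M$ is a $(W\setminus A,Y)$-cut. We call $X$ \emph{admissible} if $|M|\le j$, the set $A$ has at most $q$ sources from each group, and $M$ is closest to $W\setminus A$.

The \emph{list} $L(Y)$ consists of the inclusion-minimal blocking sets of $Y$ that are admissible. By Lemma~\ref{lem:closest}(b), subsets of admissible sets are admissible. Therefore
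\begin{equation}\label{eq:star}
\text{every admissible set that blocks $Y$ contains a member of $L(Y)$.}
\end{equation}

\begin{lemma}\label{lem:size}
$|L(Y)|=Q^{\bigo(1)}$.
\end{lemma}
\begin{proof}
Let $M\cup A\in L(Y)$. Then $M$ is a closest minimal $(W\setminus A,Y)$-cut, and $M$ determines $A$. Take $W_0$ from Lemma~\ref{lem:closest}(d). Form $W'$ by sampling each source with probability $1/(Q+1)$. With probability at least $(Q+1)^{-\kappa}/3$ we have $W_0\subseteq W'\subseteq W\setminus A$, and then $M$ is an important $(W',Y)$-cut. By Property~\ref{prop:imp}, $|L(Y)|\le3\cdot4^k(Q+1)^\kappa$.
\end{proof}

A family is \emph{complete} for $Y$ if it contains $L(Y)$ and all its members block $Y$. The next step is analogous to the filtering of cuts in~\cite{AGI}.

\begin{lemma}\label{lem:prune}
Suppose that we have a complete family for $Y$, and one for the tail of each edge that occurs in it, all of size $\softo(1)$. Then $L(Y)$ can be computed in $\softo(1)$ time.
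\end{lemma}
\begin{proof}
Discard the sets with too many edges or too many sources in a group. For each remaining $X=M\cup A$ in the family of $Y$, try all ways of replacing every $e\in M$ either by itself or by $M'$, where $M'\cup A'$ belongs to the family of the tail of $e$ and $A'\subseteq A$. The resulting edge set $N$ covers $M$ with respect to $W\setminus A$. If $N\ne M$ and $|N|\le|M|$, then $X$ is not admissible and we discard it.

Conversely, suppose that $M$ is not closest. Let $N^*$ be a closest set that covers it, with $|N^*|\le|M|$. Then $N^*\cup A$ is admissible and blocks the tails of $M\setminus N^*$. By~\eqref{eq:star}, some replacement gives $N\subseteq N^*$. Since $M\not\subseteq N^*$, we have $N\ne M$, and $X$ is discarded. So exactly the admissible members survive. The inclusion-minimal survivors form $L(Y)$.
\end{proof}

\subsection{Encoding and decoding for integer matrix product}

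We say that families $\cF_1,\dots,\cF_t$ of item sets \emph{describe} $Y$ if
\begin{enumerate}
\item[(i)] every item set that contains a member of each $\cF_i$ blocks $Y$, and
\item[(ii)] every member of $L(Y)$ contains a member of each $\cF_i$.
\end{enumerate}
For example, by~\eqref{eq:star}, a vertex $v\notin W$ is described by the families $L(u)\cup\{\{(u,v)\}\}$, one for each edge $(u,v)$. We always have $t\le n^{\bigo(1)}$, and each family has total size $Q^{\bigo(1)}$.

Identify the items with distinct nonzero integers of $\bigo(\log n)$ bits, their \emph{codes}. Reserve $Q+1$ further codes, called \emph{dummies}. For a family $\cF$, let $\Omega_\cF$ consist of the dummies and the sources that occur in $\cF$. For $x\in\mathbb{R}^k$ and $a\in\Omega_\cF$ define
\[
w_a^\cF(x)=\prod_{\substack{N\cup B\in\cF\\ a\notin B}}\ \Bigl(\sum_{e\in N}\ \prod_{l=1}^k(x_l-e)^2\Bigr),
\qquad
\mu_i^\cF(x)=\sum_{a\in\Omega_\cF}a^i\,w_a^\cF(x).
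\]
Here $N$ and $B$ are the edges and the sources of a member of $\cF$. Put $w_a^\cF=0$ for $a\notin\Omega_\cF$. The factor for $N\cup B$ is nonnegative, and it vanishes exactly when every edge of $N$ is a coordinate of $x$.

The \emph{signature} of $\cF$ is the vector of coefficients of $\mu_0^\cF,\dots,\mu_{2Q}^\cF$. It can be computed in $\softo(1)$ time and occupies $Q^{\bigo(1)}$ words. In particular, it has constant length when the number of groups is constant.

\begin{lemma}\label{lem:decode}
If $\cF_1,\dots,\cF_t$ describe $Y$, then a complete family for $Y$ can be computed from the sum of their signatures in $\softo(1)$ time.
\end{lemma}
\begin{proof}
Let $w_a$ and $\mu_i$ be the sums of the corresponding polynomials over the $t$ families. Let $M(x)$ be the set of edges that occur in the families and are coordinates of $x$. The set $\{a:w_a(x)>0\}$ depends only on $M=M(x)$. We denote it by $\Lambda(M)$. It can only shrink as $M$ grows.

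Suppose that $|\Lambda(M)|\le Q$. Some dummy is missing from $\Lambda(M)$, so each family has a member whose edges lie in $M$, and then all dummies are missing. For any source $a\notin\Lambda(M)$, each family has a member inside $M\cup(W\setminus\{a\})$. By (i), $a$ does not reach $Y$ in $\Gamma\setminus M$. Hence $M\cup\Lambda(M)$ blocks $Y$.

Now let $M\cup A\in L(Y)$. By (ii) we have $\Lambda(M)\subseteq A$. Minimality then implies that all edges of $M$ occur in the families and that
\begin{equation}\label{eq:iso}
\Lambda(M)=A,\qquad \Lambda(M_0)\supsetneq A\quad\text{for all }M_0\subsetneq M.
\end{equation}

We recover $\Lambda$ by Prony's method, as in sparse interpolation~\cite{BT}. For $0\le p\le Q$, let $\Phi_p(x)$ be the determinant of
\[
\bigl(\mu_{i+i'}(x)\bigr)_{0\le i,i'\le p}=\sum_a w_a(x)\,(1,a,\dots,a^p)^{\top}(1,a,\dots,a^p).
\]
Since $w_a(x)\ge0$, the kernel of this matrix consists of the polynomials of degree at most $p$ that vanish on $\Lambda(M(x))$. Thus $\Phi_p(x)=0$ if and only if $|\Lambda(M(x))|\le p$. For the least such $p$, the kernel is spanned by one polynomial, whose roots are $\Lambda(M(x))$.

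For all $p\le Q$ and $r\le j$, we list the isolated real zeros of $\Phi_p(x_1,\dots,x_r,0,\dots,0)$ in $\mathbb{R}^r$. For $r=0$ this means testing the origin. With a fixed number of variables, cylindrical algebraic decomposition does this deterministically, in time polynomial in the degree and the bit length of the coefficients~\cite{Collins,BPR}. Each coordinate of an isolated zero is the code of an edge in the families, since otherwise it could be perturbed. For each such zero we output the blocking set $M(x)\cup\Lambda(M(x))$.

Let $M\cup A\in L(Y)$, and let $x\in\mathbb{R}^{|M|}$ enumerate $M$. Every $x'\ne x$ close to $x$ has $M(x')\subsetneq M$. By~\eqref{eq:iso}, $x$ is an isolated zero for $p=|A|$. So $M\cup A$ is output.
\end{proof}

\section{Decomposing strongly connected graphs}\label{sec:scc}

In this section $G$ denotes a simple digraph with $N\le n$ vertices, and $\varepsilon=1/(8(k+1))$. Our goal is the following theorem. The vertices of the set $U$ are called \emph{terminals}.

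\begin{theorem}\label{thm:sep}
Fix $0<\gamma\le\varepsilon$. If $G$ is strongly connected, we can find in $\softo(N^2)$ time a vertex set $U$ of one of the following two kinds.
\begin{description}
\item[Light:] $|U|\le q$, and every SCC of $G\setminus U$ has at most $(1-\gamma)N$ vertices.
\item[Heavy:] $|U|>q$, and every SCC of $G\setminus U$ has at most $\gamma N$ vertices. Moreover, for every set $F$ of at most $k$ edges, one SCC of $G\setminus F$ contains all but at most $q/2$ terminals.
\end{description}
\end{theorem}

In the heavy case, this SCC is the only one with more than half of the terminals. We denote it by $\core(F)$.

\subsection{Sparse subgraphs that tolerate failures}

A spanning subgraph $H$ of $G$ is a \emph{preserver to} a vertex set $R$ if, for every set $F$ of at most $k$ edges, the same vertices reach $R$ in $H\setminus F$ as in $G\setminus F$. A \emph{preserver from} $R$ is defined symmetrically. Baswana, Choudhary and Roditty~\cite{BCR} construct sparse preservers in time that is cubic for dense graphs. We speed this up by combining their local step, stated here for outgoing edges, with Kao's cycle separators.

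\begin{property}[\cite{BCR}]\label{prop:bcr}
Given a digraph, a vertex $x$, a vertex set $R$ and a constant $f$, one can select in linear time $\bigo(1)$ edges leaving $x$ with the following guarantee. After the removal of any set of at most $f$ edges, if $x$ reaches $R$, then it does so without using an unselected edge leaving $x$.
\end{property}

\begin{property}[\cite{Kao,AAK}]\label{prop:kao}
Every strongly connected digraph has a simple cycle, possibly a single vertex, such that deleting its vertices leaves no SCC with more than half of the original vertices. It can be found in near-linear time.
\end{property}

\begin{lemma}\label{lem:pres}
A preserver to (or from) $R$ with $\softo(N)$ edges can be computed in $\softo(N^2)$ time.
\end{lemma}
\begin{proof}
The SCCs of $G$ are \emph{blocks}. In each block we delete the cycle of Property~\ref{prop:kao}, call the remaining SCCs its sub-blocks, and recurse. There are at most $\log_2N+1$ levels, and the cycles partition the vertices. Order the vertices so that each block is contiguous and sibling blocks, including those at the top level, appear in reverse topological order.

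Initially, $H$ consists of the cycles together with a spanning in-tree and out-tree of every block, with a common root. Let $E^-$ contain a new reversed copy of every cycle edge. To \emph{relax} a vertex $x$, apply Property~\ref{prop:bcr} with $f=2k$ to the union of $H$, $E^-$ and all edges of $G$ leaving $x$. Then add to $H$ the selected edges that belong to $G$. A \emph{sweep} relaxes all vertices in order. We perform $2(p+1)$ sweeps, where $p=\lceil k(\log_2N+2)\rceil$. The size and time bounds follow.

To prove correctness, fix $F$ with $|F|\le k$. Let $Y$ be the set of vertices that reach $R$ in $H\setminus F$ for the \emph{final} $H$. All edges of $H$ that enter $Y$ are in $F$. Each cycle leaves $Y$ as often as it enters, so at most $k$ edges of $E^-$ enter $Y$. Add these to $F$ to obtain a set $\widehat F$ of size at most $2k$.

Call a vertex \emph{alive} if it reaches $R$ in $(H\cup E^-)\setminus\widehat F$ for the \emph{current} $H$. No edge of this graph enters $Y$, so alive vertices lie in $Y$. If $x$ is relaxed while it has an edge of $G\setminus F$ to an alive vertex, then $x$ becomes alive.

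A block is \emph{damaged} if it contains both ends of an edge of $F$. From the cycles of the damaged blocks, remove $F$ and the vertices outside $Y$, and call the remaining connected parts \emph{pieces}. A piece is a whole cycle or begins at the head of an edge of $F$, so there are at most $p$ pieces. Every piece and every undamaged block is strongly connected in $(H\cup E^-)\setminus\widehat F$ from the start.

Suppose that some vertex outside $Y$ reaches $R$ in $G\setminus F$. Then there is a path $P$ in $G\setminus F$ from some $v\notin Y$ to $R$ whose other vertices lie in $Y$. Consider two consecutive sweeps. Let $y$ be the first vertex of $P$ that is alive before them. Let $x$ be the last vertex before $y$ that equals $v$ or lies on the cycle of a damaged block. The vertices strictly between $x$ and $y$ lie in maximal undamaged blocks, and an edge between two such blocks leads to the one that is swept earlier. So the first sweep makes all these vertices alive, and the second makes $x$ alive. Then $x\in Y$, so $x\ne v$, and a new piece has become alive. This cannot happen $p+1$ times.
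\end{proof}

\subsection{Choosing the terminals}

A vertex set is \emph{small} if it has at most $\varepsilon N$ vertices. A set $X$ is an \emph{out-set} if $|\delta^+(X)|\le k$, and an \emph{in-set} if $|\delta^-(X)|\le k$. The next proof uses path reversal in the manner of the local cut searches of Chechik et al.~\cite{CHILP}.

\begin{lemma}\label{lem:net}
Let $N\ge1/\varepsilon$. In $\bigo(N^2)$ time we can find either an out-set with between $N/4$ and $3N/4$ vertices, or a set $R$ of $\bigo(1)$ vertices that is not contained in the union of any small out-set and any small in-set.
\end{lemma}
\begin{proof}
We use a recursion of depth $k$. A call at depth $i$ holds a graph $G'$ obtained from $G$ by reversing $i$ paths, one after another. Reversing a path changes $|\delta^+(X)|$ by at most one. It lowers $|\delta^+(X)|$ if the path starts in $X$ and ends outside $X$.

If no SCC of $G'$ has more than $N/2$ vertices, take a suffix of the topological order of its SCCs with between $N/4$ and $3N/4$ vertices. No edge of $G'$ leaves this set, so it is an out-set of $G$, and we stop.

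Otherwise take a spanning out-tree and a spanning in-tree of the largest SCC. Let $b=\lceil\varepsilon N\rceil$. Working from the leaves, cut from each tree $k+1$ edge-disjoint subtrees with between $b$ and $2b-1$ edges each. This is possible because $(2k+1)b\le N/2-2$. None of these subtrees is small. Add their roots to $R$. If $i<k$, then for each root $z$ of an out-subtree and each root $z'\ne z$ of an in-subtree, recurse on $G'$ with a path from $z'$ to $z$ reversed.

Suppose that $R\subseteq X^+\cup X^-$ for a small out-set $X^+$ and a small in-set $X^-$. Consider a call at depth $i$ in whose graph $|\delta^+(X^+)|$ and $|\delta^-(X^-)|$ are at most $k-i$. The initial call is one. Some out-subtree has no edge leaving $X^+$. It is not small, so its root $z$ lies outside $X^+$, and hence in $X^-$. Likewise, some in-subtree has its root $z'$ in $X^+\setminus X^-$. The path from $z'$ to $z$ leaves $X^+$, so $i<k$, and reversing it lowers both quantities. Thus there is such a call at every depth, which is impossible.
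\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
If $N\le q$, let $U$ be the whole vertex set. Otherwise $N\ge1/\varepsilon$, and we apply Lemma~\ref{lem:net}. For an out-set (resp., in-set) $X$, let $\partial X$ be the set of the at most $k$ ends in $X$ of its leaving (resp., entering) edges. Every SCC of $G\setminus\partial X$ lies inside $X$ or avoids $X$. So if the lemma returns an out-set $X$, then $U=\partial X$ is light. Assume that it returns $R$.

\emph{A family of cuts.}
For each nonempty $R'\subseteq R$, compute a preserver $H$ from $R'$. For each $v\notin R'$, list the important $(R',v)$-cuts $M$ of $H$ of size at most $k$. For each of them compute the set $T_M$ of vertices unreachable from $R'$ in $H\setminus M$. This set is the same in $G\setminus M$, so it is an in-set. Put it in a family $\cX$ unless its complement is small. Repeat the construction on the reverse graph, which adds out-sets to $\cX$. The family has $\bigo(N)$ members and takes $\softo(N^2)$ time to build.

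We claim that for every in-set $T$ with complement $S$, one of $S$ and $T$ is contained in the union of $2^k$ members of $\cX$. By the choice of $R$, either $R\cap S$ lies in no small out-set or $R\cap T$ lies in no small in-set. By symmetry, assume the former, and let $R'=R\cap S$. By Lemma~\ref{lem:closest}(a), $\delta^-(T)$ is covered by a set $M^*$ of at most $k$ edges that is closest to $R'$. For each $v\in T$, the set $M^*$ contains a minimal $(R',v)$-cut $M$, which is closest too. Both properties depend only on reachability from $R'$ after at most $k$ failures. So they also hold in $H$, and $M$ was listed. The complement of $T_M$ is an out-set containing $R'$, so it is not small. Hence $v\in T_M\in\cX$. Since $M^*$ has at most $2^k$ subsets, the claim follows.

If some $X\in\cX$ has more than $\gamma N$ vertices, then $U=\partial X$ is light. Assume that there is no such $X$.

\emph{Exchanging terminals.}
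Start with all vertices in $U$. While some $X\in\cX$ has $|U\cap X|>k$, replace $U$ by $(U\setminus X)\cup\partial X$. After this step, each SCC of $G\setminus U$ lies inside $X$ or inside an earlier SCC, so it has at most $\gamma N$ vertices. Each step decreases $|U|$ and inserts at most $k$ vertices. Thus $U$ undergoes $\bigo(N)$ insertions and deletions, and all counts $|U\cap X|$ can be maintained in $\bigo(N^2)$ total time.

If $|U|\le q$ at the end, then $U$ is light. Otherwise let $|F|\le k$, and order the SCCs of $G\setminus F$ topologically. Each prefix is an in-set of $G$. By the claim, the prefix or its complement has at most $k2^k$ terminals. Take the first SCC at which the prefix has more than $k2^k$ terminals. At most $2k2^k\le q/2$ terminals lie outside this SCC, so $U$ is heavy.
\end{proof}

\section{All-pairs minimum cuts in general graphs}\label{sec:general}

We return to the input graph $G$ and build a tree of \emph{clusters}. The top cluster is $V$. It has depth $0$ and no terminals, and it counts as light. The children of a cluster $C$ with terminal set $U$ are the SCCs of $G[C\setminus U]$. Each child gets its terminals, and its kind, from Theorem~\ref{thm:sep}. The constant $\gamma$ is chosen in Section~\ref{sec:time}. The tree has depth $\bigo(\log n)$.

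In each heavy cluster $C$ we fix $q$ terminals, called \emph{roots}, and compute preservers of $G[C]$ to and from each root. Every core contains a root, so $\core(F)$ can then be found in $\softo(|C|)$ time for any $F$ with $|F|\le k$. Edges of $F$ outside $G[C]$ are ignored here. This preprocessing takes $\softo(n^2)$ time in total.

\subsection{Instances and branches}

An \emph{instance} at a cluster $C$ of depth $d$ consists of a set $F\subseteq E$ with $|F|\le k$ and a digraph $\Gamma$ as in Section~\ref{sec:dag}. The digraph has $d+1$ groups of sources and edge budget $j=k-|F|$, and it satisfies:
\[
\Gamma[C]=G[C]\setminus F,\qquad C\text{ contains no source},\qquad\text{no edge of $\Gamma$ leaves }C.
\]
Thus $Q=q(d+1)$. Let $\Gamma^0$ be $\Gamma$ without the edges of $\Gamma[C]$. The \emph{entry list} $I(x)$ of $x\in C$ is its list in $\Gamma^0$. By locality and~\eqref{eq:star}, an admissible set of $\Gamma$ that blocks $x$ in $\Gamma^0$ contains a member of $I(x)$. We are given the entry lists and the lists of all vertices outside $C$. To \emph{solve} the instance is to compute $L(v)$ for all $v\in C$.

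For each $s\in V$ we create one instance at the top cluster. It has $F=\emptyset$, and $\Gamma$ is $G$ together with a single source $s^*$ and $k+1$ parallel edges $(s^*,s)$. Here $I(s)=\{\{s^*\}\}$ and $I(x)=\{\emptyset\}$ for $x\ne s$. For $t\ne s$, the members of $L(t)$ that omit $s^*$ are $(s,t)$-cuts of $G$ of size at most $k$. By Lemma~\ref{lem:closest}(a), they include a minimum cut whenever $\lambda(s,t)\le k$. So it suffices to solve these $n$ instances.

The next lemma guesses the part of a cut that separates a root. Its proof uses color coding~\cite{AYZ}, followed by a vote that makes the number of guesses depend only on $Q$.

\begin{lemma}\label{lem:guess}
Given an instance at a heavy cluster $C$ and a root $r$, we can compute in $\softo(|C|)$ time a family of $Q^{\bigo(1)}$ sets, each of at most $j$ edges of $\Gamma[C]$, with the following property. Let $X=M\cup A$ be any admissible set that blocks $r$, and let $D$ be the set of vertices that reach $r$ in $\Gamma[C]\setminus M$. Then the set $F'\subseteq M$ of edges of $\Gamma[C]$ entering $D$ belongs to the family.
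\end{lemma}
\begin{proof}
Let $P$ be the set of vertices of $C$ that $X$ does not block in $\Gamma^0$. It is disjoint from $D$. Let $M_C$ be the part of $M$ in $\Gamma[C]$. A walk from $W\setminus A$ whose first edge of $M$ lies in $M_C$ enters $C$ at a vertex of $P$ and stays in $C$. So if $N$ covers $M_C$ in $\Gamma[C]$ with respect to $P$, then $N\cup(M\setminus M_C)$ covers $M$ in $\Gamma$. Hence $M_C$ is closest to $P$ in $\Gamma[C]$, and so is $F'$. In particular, $P$ reaches the tail of each $e\in F'$ while avoiding $F'\setminus\{e\}$. Thus $F'$ is a closest minimal $(P,r)$-cut of $\Gamma[C]$.

By Lemma~\ref{lem:closest}(c,d), there is $P_0\subseteq P$ with $|P_0|\le\kappa$ such that $F'$ is an important $(P',r)$-cut of $\Gamma[C]$ whenever $P_0\subseteq P'\subseteq P$. Let $H$ be the preserver of $G[C]$ to $r$. Importance depends only on which vertices reach $r$ after at most $j$ deletions, so $F'$ is then important in $H\setminus F$ as well.

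For each $x\in P_0$, choose a source $a_x\notin A$ that reaches $x$ in $\Gamma^0\setminus M$. Let $Z$ consist of $X$, the sources $a_x$, and all items in the lists $I(x)$ for $x\in P_0$. Then $|Z|\le z$ for a known bound $z=Q^{\bigo(1)}$. By~\cite{FKS}, there is an explicit distribution on $\softo(1)$ functions $h$ from the items to $\{1,\dots,4z^2\}$ that is injective on any given $z$ items with probability at least $1/2$. (Reduce the codes modulo a random prime among the first $\bigo(z^2\log n)$, and then apply a random linear hash function.)

For every $h$ and all $\alpha,\beta\subseteq\{1,\dots,4z^2\}$ with $|\alpha|\le k$ and $|\beta|\le\kappa$, the algorithm does the following. It marks the edges $e$ with $h(e)\in\alpha$ and the sources $a$ with $h(a)\notin\beta$. It forms the set $P'$ of all $x\in C$ such that no member of $I(x)$ is entirely marked. It then lists the important $(P',r)$-cuts of $H\setminus F$ of size at most $j$. Finally, it outputs the cuts that are listed with probability at least $1/2$ over $h$. Each $h$ lists $Q^{\bigo(1)}$ cuts, so the output has $Q^{\bigo(1)}$ members.

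Suppose that $h$ is injective on $Z$, and take $\alpha=h(M)$ and $\beta=\{h(a_x):x\in P_0\}$. All of $X$ is marked, so $P'\subseteq P$. For $x\in P_0$, an entirely marked member of $I(x)$ would omit $a_x$ and have all its edges in $M$, so it would not block $x$. Hence $P_0\subseteq P'$, and $F'$ is listed.
\end{proof}

Let $U$ be the terminal set of $C$. The \emph{branches} of an instance are the following pairs $(F',U')$:
\begin{itemize}
\item $(\emptyset,U)$;
\item if $C$ is heavy, $(F',\,U\setminus\core(F\cup F'))$, where $F'$ is empty or is a set given by Lemma~\ref{lem:guess} for some root.
\end{itemize}
A branch defines a digraph $\Gamma'$ with edge budget $j-|F'|$. Delete $F'$ from $\Gamma$. For each $u\in U$, create a copy $u^+$ and make it the tail of all edges that left $u$. Edges keep their identities. The copies $u^+$ with $u\in U'$ form a new group of sources. The other copies are not sources. We write $L'$ for lists in $\Gamma'$.

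\begin{lemma}\label{lem:branch}
Let $X=M\cup A$ be admissible in $\Gamma$, and let $T$ be the set of vertices that it blocks. There is a branch $(F',U')$ with $F'\subseteq M$ and $U\setminus U'\subseteq T$ such that
\[
X'=(X\setminus F')\cup\{u^+:u\in U'\cap T\}
\]
is admissible in $\Gamma'$ and blocks $T$ in $\Gamma'$.
\end{lemma}
\begin{proof}
If $|T\cap U|\le q$, take $(\emptyset,U)$. Otherwise $C$ is heavy and $T$ meets $\core(F\cup M)$. No edge of $\Gamma\setminus M$ enters $T$, so $T$ contains this core. Let $r$ be a root in the core, and take $D\subseteq T$ and $F'$ from Lemma~\ref{lem:guess}. The set $\core(F\cup F')$ contains $\core(F\cup M)$, and hence $r$. No edge of $\Gamma[C]\setminus F'$ enters $D$, so $\core(F\cup F')\subseteq D$. Take $U'=U\setminus\core(F\cup F')$. In both cases $U\setminus U'\subseteq T$ and $|U'\cap T|\le q$.

A walk in $\Gamma'\setminus M$ from a source outside $X'$ corresponds to a walk in $\Gamma\setminus M$ from a vertex outside $T$. So $X'$ blocks $T$.

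It remains to show that $M\setminus F'$ is closest in $\Gamma'$ to the sources outside $X'$. Let $N$ cover it, with $|N|\le|M\setminus F'|$. Consider a walk in $\Gamma$ from $W\setminus A$ whose last edge is in $M\setminus F'$ and whose other edges avoid $M$. No tail of an edge of this walk is in $T$. If no tail is in $U$, it is also a walk of $\Gamma'$. Otherwise let $u$ be the last tail in $U$. Then $u^+$ is a source outside $X'$, and the rest of the walk is a walk of $\Gamma'$ from $u^+$. In either case the walk meets $N$. So $N\cup F'$ covers $M$ in $\Gamma$. Therefore $N\cup F'=M$, that is, $N=M\setminus F'$.
\end{proof}

\begin{lemma}\label{lem:merge}
Suppose that for every branch we know $L'(U\setminus U')$ and $L'(x)$ for all $x\in C$. Then the instance can be solved in $\softo(|C|)$ time.
\end{lemma}
\begin{proof}
For each $v\in C$ and each branch, we build item sets $Z$ in all possible ways as follows. Start with the union of a member of $L'(v)$ and a member of $L'(U\setminus U')$. While $Z$ contains a new source $u^+$ that has not been treated, treat it by adding to $Z$ a member of $L'(u)$. Give up if $Z$ acquires more than $q$ new sources. Otherwise, output the set $Z^*$ obtained from $Z$ by removing the new sources and adding $F'$. Each $Z$ takes at most $q+2$ choices, so there are $Q^{\bigo(1)}$ outputs for each $v$.

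We show that $Z^*$ blocks $v$ in $\Gamma$. In $\Gamma'$, the set $Z$ blocks
\[
Y=\{v\}\cup(U\setminus U')\cup\{u\in U':u^+\in Z\}.
\]
Suppose that a walk of $\Gamma$ from $W$ to $v$ avoids $Z^*$, and truncate it at its first vertex in $Y$. If no earlier vertex is in $U$, it is a walk of $\Gamma'$. Otherwise let $u$ be the last earlier vertex in $U$. Since $u\notin Y$, the copy $u^+$ is a source outside $Z$, and the rest of the walk is a walk of $\Gamma'$ from $u^+$. In either case $Z$ fails to block $Y$, a contradiction.

Now let $X\in L(v)$, and take the branch and the set $X'$ of Lemma~\ref{lem:branch}. The set $X'$ blocks $v$, $U\setminus U'$, and each $u\in U'$ with $u^+\in X'$. By~\eqref{eq:star}, all choices can be made inside $X'$. Then $Z^*\subseteq X$, and equality holds because $X$ is minimal. So we have complete families for all $v\in C$, and Lemma~\ref{lem:prune} gives the lists.
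\end{proof}

\subsection{The algorithm and its running time}\label{sec:time}

In a branch, the vertices outside $C$ keep their lists by locality, except that members over the new edge budget are dropped. We divide the other vertices of $\Gamma'$ into an ordered sequence of \emph{parts}: the copies of the terminals, then the children of $C$ in topological order, and then $U$. This sequence is the same for all instances and branches at $C$. Edges between parts go forward, and the first and last parts contain no edges.

Let $x\in C$, and consider $\Gamma'$ without the edges inside the part of $x$. In this graph, $x$ is described by $I(x)$ together with the families
\begin{equation}\label{eq:fam}
L'(u)\cup\{\{(u,x)\}\},\qquad (u,x)\text{ an edge of $\Gamma'$ from an earlier part.}
\end{equation}
Since $x$ reaches neither the earlier parts nor the vertices outside $C$, the edge $(u,x)$ occurs in only one of these families. We number the vertices, use positive codes in general, and give $(u,x)$ the code $-u$ while decoding at $x$. The signature of~\eqref{eq:fam} then depends only on $u$ and the branch.

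The algorithm solves all instances at a cluster $C$ together:
\begin{enumerate}
\item Generate the branches of every instance. In each branch, set $L'(u^+)=\{\{u^+\}\}$ for $u\in U'$ and $L'(u^+)=\{\emptyset\}$ for $u\in U\setminus U'$.
\item Process the other parts in order. For each branch and each vertex $x$ of the current part, add the signatures of $I(x)$ and of the families~\eqref{eq:fam}, and apply Lemmas~\ref{lem:decode} and~\ref{lem:prune}.
\begin{enumerate}
\item If the part is a child $C'$, we obtain its entry lists. Each branch gives an instance at $C'$, consisting of $F\cup F'$ and of $\Gamma'$ without the later parts. Solve all these instances in one recursive call.
\item If the part is $U$, we obtain $L'(u)$ for $u\in U$.
\end{enumerate}
\item In each branch, the lists $L'(u)$ with $u\in U\setminus U'$ describe $U\setminus U'$. Compute $L'(U\setminus U')$ by Lemmas~\ref{lem:decode} and~\ref{lem:prune}. Then apply Lemma~\ref{lem:merge} to each instance.
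\end{enumerate}
The graphs $\Gamma$ and $\Gamma'$ are never built explicitly. The list of a vertex outside $C$ is looked up, in $\softo(1)$ time, in the ancestor branch that stores it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness follows from the lemmas above, by induction on the cluster tree.

Let $C$ have depth $d$ and $h$ heavy proper ancestors. Let $b_C\ge n$ be the total number of branches at $C$. An instance has one branch with $F'=\emptyset$ at a light cluster, and at most two at a heavy cluster. It has $Q^{\bigo(1)}$ other branches, and these can be taken at most $k$ times on the way down from the top cluster. Hence
\[
b_C\le n\,2^h\,Q^{\bigo(1)}.
\]
Apart from adding up the signatures of~\eqref{eq:fam}, the work at $C$ is $\softo(b_C|C|)$.

We add up these signatures by divide and conquer. Take a range of consecutive parts with $N\le2|C|$ vertices in total, and split it around the part that holds its median vertex. Process the left range recursively, and add the contributions of its edges to the rest of the range. Process the median part, and add the contributions of its edges to the right range. Finally, process the right range recursively.

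Each of these two additions is one matrix product for all branches together. The left factor has one column for each sending vertex and one row for each branch and each word of a signature. The right factor is a submatrix of the adjacency matrix of $G$. Afterwards we subtract, in each branch, the contributions of the at most $k$ edges of $F\cup F'$. There are $b_CQ^{\bigo(1)}\ge N/2$ rows, so the product costs $b_CQ^{\bigo(1)}N^{\omega-1}$. The two subranges have at most $N/2$ vertices each, and $\omega>2$. So all products at $C$ cost $b_CQ^{\bigo(1)}|C|^{\omega-1}$.

Put $\eta=(\omega-2)/2$, and choose $\gamma\le\varepsilon$ with $2\gamma^\eta\le(1-\gamma)^\eta$. Since $|C|\le n\gamma^h(1-\gamma)^{d-1-h}$, we have
\begin{equation}\label{eq:decay}
2^h|C|^\eta\le n^\eta(1-\gamma)^{\eta(d-1)}.
\end{equation}
Clusters of equal depth are disjoint, and $|C|^{\omega-1}\le|C|^{1+\eta}n^\eta$. Thus the total cost of the products is
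\[
\bigo\Bigl(n^{2+2\eta}\sum_{d\ge0}(d+1)^{\bigo(1)}(1-\gamma)^{\eta(d-1)}\Bigr)=\bigo(n^\omega).
\]
By~\eqref{eq:decay} we also have $b_C=\softo(n^{1+\eta})$. So all other work takes $\softo(n^{2+\eta})=\bigo(n^\omega)$ time.

For the second bound, take $\eta=\delta/2$ and add the signatures one edge at a time. Each edge of $G$ joins two different parts at exactly one cluster. The total time is $\softo(mn^{1+\eta})=\bigo(mn^{1+\delta})$.
\end{proof}

\section{Matching lower bound}\label{sec:lower}

The pairs whose minimum cut is empty are exactly those missing from the transitive closure, and transitive closure is equivalent to Boolean matrix multiplication~\cite{FM}. So, for every $k$, an $o(n^\omega)$ algorithm for our problem would multiply Boolean matrices in $o(n^\omega)$ time. This observation, made for $k=1$ in~\cite{GGIPU}, shows that Theorem~\ref{thm:main} is optimal up to a constant factor unless Boolean products can be computed asymptotically faster than the integer products that we use.

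\section{Extensions}\label{sec:ext}

\subsection{Vertex-disjoint paths}

We use the usual splitting reduction. Replace each vertex $v$ by an edge $(v_{\rm in},v_{\rm out})$, and each edge $(u,v)$ by $(u_{\rm out},v_{\rm in})$. The maximum number of internally vertex-disjoint paths from $s$ to $t$ is then $\lambda(s_{\rm out},t_{\rm in})$. In a minimum cut, every edge other than $(s_{\rm out},t_{\rm in})$ has an end that belongs to a vertex outside $\{s,t\}$. Choosing one such vertex per edge, together with the edge $(s,t)$ if it exists, gives a minimum separator. So Theorems~\ref{thm:main} and~\ref{thm:rand} hold for vertex-disjoint paths as well.

\subsection{Large values of $k$}

We use the algebraic approach of~\cite{CLL,AJ} to obtain connectivity values under edge deletions. Random sampling then reveals a minimum cut one edge at a time.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
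We may assume that $k\le n$.

\emph{An oracle.}
Let $G'$ be $G$ with some edges doubled. Form a digraph with $k+1$ copies of each vertex and one node for each edge $(u,v)$ of $G'$. This node has arcs from all copies of $u$ and to all copies of $v$. The maximum number of vertex-disjoint paths from the copies of $s$ to those of $t$ is $\min(k+1,\lambda_{G'}(s,t))$.

Let $K$ be the adjacency matrix of this digraph, with independent random weights from a sufficiently large prime field of size $n^{\bigo(1)}$. With high probability, the maximum number of vertex-disjoint paths between two given node sets equals the rank of the corresponding submatrix of $(I-K)^{-1}$. This is the standard linear representation of gammoids~\cite{IP}, combined with the Schwartz--Zippel lemma. Eliminating the edge nodes leaves a Schur complement of order $(k+1)n$, to which each edge contributes a term of rank one with $k+1$ nonzero rows and columns. We invert it in $\softo((kn)^\omega)$ time. By the Woodbury identity, we can then find $\min(k+1,\lambda(s,t))$ after any $2k$ edge deletions in $k^{\bigo(1)}\softo(1)$ time.

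\emph{Finding one edge.}
Fix $s$, $t$ and a set $F$ of fewer than $k$ edges with $1\le\lambda_{G\setminus F}(s,t)\le k$. Below, minimum cuts are minimum $(s,t)$-cuts of $G\setminus F$. An edge is \emph{pivotal} for $Z\subseteq E$ if $Z$ contains a minimum cut and the edge lies in every minimum cut contained in $Z$. A set has at most $k$ pivotal edges.

Let $\rho_i$ be the probability that a uniformly random set of $i$ edges has a pivotal edge. We argue as in the Margulis--Russo formula. In a random order of $E$, the shortest prefix that contains a minimum cut ends with an edge that is pivotal for it. So this prefix has length $i$ with probability at most $k\rho_i/i$, and therefore $\sum_i\rho_i/i\ge1/k$. Choose $i\le m$ with probability proportional to $1/i$, and then a random set $Z$ of $i$ edges. With probability $\Omega(1/(k\log n))$, there are a minimum cut $M\subseteq Z$ and a pivotal edge $e\in M$. Form $Y$ by sampling each edge with probability $1/(k+1)$. Then $Y\cap M=\{e\}$ with probability $\Omega(1/k)$.

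Give the edges binary names. For each bit position $b$, let $G_b$ be obtained by doubling the edges outside $Z$ and the edges of $Y$ whose $b$-th bit is $1$. Removing $F$ from $G_b$ means removing all copies. We have $\lambda_{G_b\setminus F}(s,t)=\lambda_{G\setminus F}(s,t)$ if and only if some minimum cut has no doubled edge. When both events above occur, this holds exactly if the $b$-th bit of $e$ is $0$. So the oracles for the graphs $G_b$ spell out the name of $e$. The oracle for $G$ tests whether deleting the proposed edge lowers the connectivity.

\emph{All pairs.}
The samples do not depend on $s$, $t$ or $F$. We run $k$ rounds, each with $\bigo(k^2\log^2n)$ fresh samples shared by all pairs. Every pair with $\lambda(s,t)\le k$ starts with $F=\emptyset$. With high probability, each round adds to $F$ an edge that lowers the remaining connectivity by one, until it is zero. At that point $F$ is a minimum cut. We build $k^{\bigo(1)}\softo(1)$ oracles and make $k^{\bigo(1)}\softo(n^2)$ queries.
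\end{proof}

\section{An application: all dominator trees}\label{sec:app}

Georgiadis et al.~\cite{GGIPU} show how to obtain the edge-dominator trees of all start vertices in $\bigo(n^2)$ time, given a solution with witnesses for $k=1$. Vertex-dominator trees follow by splitting vertices. Using Theorem~\ref{thm:main} for the witnesses removes the logarithmic factor from their bound.

\begin{corollary}
The edge- and vertex-dominator trees of all start vertices of a digraph can be computed deterministically in $\bigo(n^\omega)$ time.
\end{corollary}

\section{Concluding remarks}

For every fixed $k$, all minimum cuts of size at most $k$, one for each pair, can be found deterministically within the time bound of transitive closure. We have not obtained a deterministic bound that is polynomial in $k$. The construction of Section~\ref{sec:scc} alone contributes a doubly exponential factor, and we do not know how to derandomize Theorem~\ref{thm:rand} even on DAGs. Our analysis also needs $\omega>2$. If matrices could be multiplied in $\bigo(n^2)$ time, it would give $\bigo(n^{2+\delta})$ for every $\delta>0$, but not $\bigo(n^2)$.

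\end{document}
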